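\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathcal{G}}

\begin{document}
\title[Ramanujan coverings in polynomial time]{Ramanujan coverings of arbitrary graphs in deterministic polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Marcus, Spielman and Srivastava, and then Hall, Puder and Sawin, proved that a finite loopless graph has coverings of every degree whose new eigenvalues do not exceed the spectral radius of its universal covering tree. We find such coverings in deterministic polynomial time, for every graph and every number of sheets, with no loss in the bound. The method is a local search for a penalised determinant, analysed by a maximum principle for the twisted adjacency operator. It uses no interlacing polynomials and allows weights, potentials and loops, so it also settles the existence problem for irregular graphs with loops. The same argument applies to twists by characters of finite order and by reflection groups.
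\end{abstract}
\maketitle

\section{Introduction}
The spectrum of a finite covering of a graph $G$ consists of the spectrum of $G$ together with the \emph{new} eigenvalues. These are the eigenvalues of the adjacency operator of $G$ twisted by a representation of its fundamental group. The benchmark for them is the spectral radius $\rho(G)$ of the universal covering tree, which is $2\sqrt{k-1}$ for a $k$-regular graph. Bilu and Linial \cite{BL} proposed to construct Ramanujan graphs by repeatedly passing to double coverings that meet this benchmark.

Marcus, Spielman and Srivastava \cite{MSS} proved that every graph has a double covering with all new eigenvalues at most $\rho(G)$. Hall, Puder and Sawin \cite{HPS} extended this to any number of sheets. Both proofs rest on expected characteristic polynomials that are hard to compute, and they leave open the problem of finding the covering efficiently.

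Several cases of this problem have been solved. Cohen \cite{Co} and Gribinski--Marcus \cite{GM} construct regular and biregular bipartite Ramanujan multigraphs in polynomial time, but not coverings of a prescribed graph. The same restriction applies to the recent construction of non-bipartite Ramanujan graphs of fixed degree in \cite{OA}. Closest to our work, Jadbabaie, Saberi and Sra \cite[Theorem 6.1]{JSS} gave a Las Vegas algorithm for double coverings of a prescribed simple bipartite graph, and Xu \cite{Xu} gave a deterministic one. The bound attained is $2\sqrt{\Delta-1}$, where $\Delta$ is the maximal degree. For irregular graphs this can be far from $\rho(G)$; for instance $\rho(K_{3,\Delta})=\sqrt2+\sqrt{\Delta-1}$.

In this paper we solve the problem in general. The new features are the following.
\begin{enumerate}
\item The bound is exactly $\rho(G)$, for every connected graph, regular or not, bipartite or not.
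\item The number of sheets is arbitrary, and the running time is polynomial in it.
\item Edge weights and potentials are allowed, so the results apply to Laplacians.
\item Loops are allowed. For irregular graphs with loops, even existence was left open in \cite{HPS}.
\end{enumerate}

\subsection{Results for coverings}
A \emph{weighted graph} $G$ is a finite connected graph, possibly with loops and multiple edges, with the following data. Let $V$ be its set of vertices and $E$ its set of oriented edges. An edge $e\in E$ has origin $o(e)$, terminus $t(e)$ and reverse $\bar e\neq e$. We are given real numbers $a_e=a_{\bar e}\neq0$ for $e\in E$ and $b_v$ for $v\in V$. They lift to any covering $H$ of $G$ and define the operator
\[
(A_Hf)(p)=b_pf(p)+\sum_{o(e)=p}a_ef(t(e)).
\]
We write $T$ for the universal covering tree and $\rho=\rho(G)$ for the maximum of the spectrum of $A_T$ on $\ell^2(T)$. The adjacency operator is the case $a_e=1$, $b_v=0$. In algorithmic statements the weights are rational, and the \emph{size} of $G$ is the number of bits needed to list its edges and weights.

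\begin{thm}\label{main}
There is a deterministic algorithm which, given a weighted graph $G$ and an integer $r\ge2$, outputs an $r$-sheeted covering of $G$ all of whose new eigenvalues are at most $\rho(G)$. Its running time is polynomial in $r$ and the size of $G$. If $G$ is not a tree, the new eigenvalues are strictly less than $\rho(G)$.
\end{thm}

For the adjacency operator of a bipartite graph the new spectrum is symmetric about $0$, and we obtain a two-sided bound.

\begin{cor}\label{bip}
Given a connected bipartite graph $G$ and $r\ge2$, one can find in deterministic polynomial time an $r$-sheeted covering with all new adjacency eigenvalues in $[-\rho(G),\rho(G)]$. In particular, for all $k,l\ge2$ and $r\ge 1$ one can construct, in time polynomial in $k,l,r$, a simple $(k,l)$-biregular bipartite graph on $r(k+l)$ vertices whose eigenvalues, apart from one copy each of $\pm\sqrt{kl}$, have absolute value at most $\sqrt{k-1}+\sqrt{l-1}$.
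\end{cor}

\begin{remark}
For non-bipartite graphs our bound is one-sided, as in \cite{MSS} and \cite{HPS}. Changing the signs of all weights bounds the new eigenvalues from below instead. We make no claim about both ends at once.
\end{remark}

\subsection{Twists by characters and reflection groups}
Let $W\subset\mathrm U(d)$ be a finite group. A \emph{labelling} is a map $\sigma:E\to W$ with $\sigma_{\bar e}=\sigma_e^{-1}$. It defines a Hermitian operator on functions $f:V\to\C^d$ by
\[
(A_\sigma f)(v)=b_vf(v)+\sum_{o(e)=v}a_e\sigma_ef(t(e)).
\]
If $W$ is the symmetric group $S_r$ acting on the vectors of $\C^r$ with coordinate sum zero, then labellings describe $r$-sheeted coverings and the spectrum of $A_\sigma$ is the new spectrum. A \emph{reflection} is an element $s\in W$ such that $s-I$ has rank one.

\begin{thm}\label{refl}
Suppose that $W$ acts irreducibly and contains a reflection. Then every weighted graph $G$ has a labelling with $\lambda_{\max}(A_\sigma)\le\rho(G)$, and the inequality can be made strict unless $G$ is a tree. If $W$ is the group of $m$-th roots of unity, $m\geq2$, such a labelling can be found deterministically in time polynomial in $m$ and the size of $G$.
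\end{thm}

For unweighted graphs without loops, the existence statement follows from \cite{HPS}. Taking $a_e=1$ and $b_v=-\deg v$ in the last assertion, we can compute a class in $H^1(G,\Z/m\Z)$ whose twisted Laplacian has no eigenvalue below the bottom of the spectrum of the Laplacian on $T$.

\begin{remark}
Several ingredients have precedents. Local search for a large determinant goes back to the exchange methods of optimal design \cite{Fe}. Controlling an extreme eigenvalue through the resolvent is the barrier method of \cite{BSS}. Potentials defined by an auxiliary convex optimisation are used in recent algorithms for the Kadison--Singer problem, see for instance \cite{Ka}. What we add is the joint maximisation over labellings and multipliers, and the maximum principle showing that the multipliers vanish.
\end{remark}

Section \ref{idea} presents the argument for double coverings of regular graphs. Section \ref{tree} collects the properties of the Green function of $T$ that we need. In Section \ref{pen} we introduce the penalised determinant and prove the maximum principle, and in Section \ref{proofs} we deduce the main results. Appendix \ref{app} shows that the quantities used by the algorithm can be computed in polynomial time.

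\section{Idea of proof}\label{idea}
Let $G$ be a simple $k$-regular graph with $k\geq3$, and let $W=\{\pm1\}$. Put
\[
\lambda=2\sqrt{k-1},\qquad g=\frac{\sqrt{k-1}}{k-2},\qquad\omega=\frac1{k-2}.
\]
These are the spectral radius of the $k$-regular tree and the values of its Green function on the diagonal and on an edge. They satisfy
\begin{equation}\label{reg}
\lambda g=1+k\omega,\qquad \omega+\omega^2=g^2.
\end{equation}
For a signing $\sigma$ and $y\in[0,\infty)^V$ let $M=\lambda I+\operatorname{diag}(y)-A_\sigma$. We maximise
\[
\log\det M-g\sum_vy_v
\]
over all pairs $(\sigma,y)$ for which $M$ is positive definite. Let $R=M^{-1}$ at a maximum.

Varying $y_v$ shows that $R_{vv}\le g$, with equality if $y_v>0$. Changing the sign of an edge $uv$ multiplies $\det M$ by $1+4(w+w^2-R_{uu}R_{vv})$, where $w=\sigma_{uv}R_{uv}$. The perturbation has only one negative eigenvalue, so $M$ stays positive definite whenever this factor is positive. Hence $w+w^2\le g^2$, and $w\le\omega$ by \eqref{reg}. If $y_v>0$ for some $v$, the $(v,v)$ entry of $MR=I$ now gives
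\[
(\lambda+y_v)g=1+\sum_{u\sim v}\sigma_{uv}R_{uv}\le1+k\omega=\lambda g,
\]
which is absurd. So $y=0$, and $\lambda_{\max}(A_\sigma)<2\sqrt{k-1}$.

Only changes of a single sign were used, so the argument applies to local maxima. It also tolerates small errors, and this turns it into an algorithm. Two further issues arise in general. With more than two sheets the multiplier at a vertex is a matrix, and the last step has to be replaced by a trace inequality. For irregular graphs the Green function near $\rho$ can be exponentially large. We deal with this by lowering $\lambda$ to $\rho$ in stages.

\section{The Green function of the universal cover}\label{tree}
If $G$ is a tree, then $T=G$ and every $A_\sigma$ is unitarily equivalent to a sum of copies of $A_G$, so all our results are trivial. From now on $G$ is not a tree. After scaling the weights we may assume that
\begin{equation}\label{norm}
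|b_v|+\sum_{o(e)=v}|a_e|\le1\qquad(v\in V).
\end{equation}
Then $\|A_T\|\le1$ and $\|A_\sigma\|\le1$ for every $\sigma$. We write
\[
n=|V|,\qquad \Delta=\max_v\#\{e:o(e)=v\},\qquad\alpha=\min_e|a_e|,\qquad B=(16/\alpha^2)^n.
\]

\subsection{Recursions}
On a tree the signs of the $a_e$ can be removed by conjugating with a diagonal matrix of signs. In this section we therefore take $a_e>0$.

Let $\lambda>\rho$ and $\G=(\lambda-A_T)^{-1}$. Let $g_v=g_v(\lambda)$ be the diagonal entry of $\G$ at a lift of $v$. Deleting a lift of $e$ from $T$ leaves a branch rooted at its terminus. Let $z_e=z_e(\lambda)$ be the diagonal entry at the root of the resolvent of that branch. The restriction of $A_T$ to a branch is at most $\rho$, so $0<g_v,z_e\le(\lambda-\rho)^{-1}$. Taking Schur complements gives the standard recursions (see \cite{ABS})
\begin{equation}\label{rec}
\frac1{z_e}=\lambda-b_{t(e)}-\sum_{\substack{o(f)=t(e)\\ f\ne\bar e}}a_f^2z_f,\qquad
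\frac1{g_v}=\lambda-b_v-\sum_{o(f)=v}a_f^2z_f,
\end{equation}
and, if $e_1,\dots,e_j$ is the geodesic from $p$ to $q$ in $T$,
\begin{equation}\label{path}
\G(p,q)=g_p\prod_{i=1}^ja_{e_i}z_{e_i}.
\end{equation}
For $\rho<\lambda\le3$ it follows from \eqref{norm} and \eqref{rec} that
\begin{equation}\label{box}
g_v\ge\tfrac14,\qquad \tfrac14\le z_e\le4/\alpha^2.
\end{equation}

Put $\omega_e=a_e^2g_{o(e)}z_e>0$. The following equations are due to Aomoto \cite{Ao}, and they replace \eqref{reg}.

\begin{lemma}\label{aomoto}
For all $v\in V$ and $e\in E$ we have
\[
(\lambda-b_v)g_v=1+\sum_{o(e)=v}\omega_e,\qquad\omega_e+\omega_e^2=a_e^2g_{o(e)}g_{t(e)}.
\]
\end{lemma}
\begin{proof}
The first identity is the second formula of \eqref{rec} multiplied by $g_v$. Put $\kappa=a_e^2z_ez_{\bar e}$. By \eqref{rec} we have $g_{o(e)}=z_{\bar e}/(1-\kappa)$ and $g_{t(e)}=z_e/(1-\kappa)$. So $\omega_e=\kappa/(1-\kappa)$, and both sides of the second identity equal $\kappa/(1-\kappa)^2$.
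\end{proof}

\subsection{Growth at the edge of the spectrum}
To reach $\rho$ exactly we need to improve on the bound $g_v\le(\lambda-\rho)^{-1}$. Write $g_{\max}=\max_vg_v$.

\begin{lemma}\label{growth}
For $\rho<\lambda\le3$ we have $g_{\max}\le B\sqrt{2/(\lambda-\rho)}$.
\end{lemma}
\begin{proof}
Let $e$ go from $u$ to $v$. By \eqref{box} and Lemma \ref{aomoto},
\[
\omega_e\ge\frac{\alpha^2g_u}4,\qquad g_v\ge\frac{\omega_e^2}{a_e^2g_u}=a_e^2z_e^2g_u\ge\frac{\alpha^2g_u}{16}.
\]
Since $G$ is connected, every $g_v$ and every $\omega_e$ is at least $h=g_{\max}/B$. Lemma \ref{aomoto} also gives
\[
a_e^2z_e^2=\frac{g_v}{g_u}\cdot\frac{\omega_e}{1+\omega_e}.
\]
So \eqref{path} shows that $\G(p,q)\ge h(1+1/h)^{-j/2}$ when $p$ and $q$ are at distance $j$. This is at least $h/2$ if $j\le h$.

The tree $T$ is infinite, so it contains a geodesic with $J=\lceil h\rceil$ vertices. Testing $\G$ on its indicator function gives
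\[
(\lambda-\rho)^{-1}\geq\|\G\|\ge Jh/2\ge h^2/2.\qedhere
\]
\end{proof}

\section{The penalised determinant}\label{pen}
Let $W$ be as in Theorem \ref{refl} and put $N=nd$. Fix a reflection in $W$ and let $m\ge2$ be its order. Consider the $W$-orbit of the line that it moves, and let $\Phi$ contain one unit vector on each line of this orbit. Then $W$ contains
\[
s_{x,\zeta}=I-(1-\zeta)xx^*\qquad(x\in\Phi,\ \zeta^m=1).
\]
By Schur's lemma,
\begin{equation}\label{frame}
\sum_{x\in\Phi}xx^*=\frac{|\Phi|}{d}I.
\end{equation}
For $S_r$ we have $d=r-1$, $m=2$ and $|\Phi|=\binom r2$, and the $s_{x,-1}$ are the transpositions. A \emph{switch} of a labelling replaces one $\sigma_e$ by $s_{x,\zeta}\sigma_e$, and $\sigma_{\bar e}$ by the inverse of this.

For $x\in\C^d$ let $x_v:V\to\C^d$ be the function equal to $x$ at $v$ and to $0$ elsewhere. Fix $\lambda$ with $\rho<\lambda\le3$. For $y\in[0,\infty)^{V\times\Phi}$ put
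\[
Y_v=\sum_{x\in\Phi}y_{v,x}xx^*,\qquad Y=\bigoplus_vY_v,\qquad M=\lambda I+Y-A_\sigma.
\]
We use $\preceq$ and $\prec$ for the usual order on Hermitian matrices.

\begin{defi}
Let
\[
F_\lambda(\sigma)=\sup_y\Big(\log\det M-\sum_{v,x}g_v(\lambda)\,y_{v,x}\Big),
\]
where $y\geq0$ runs over the points with $M\succ0$. We call $\sigma$ \emph{$\tau$-stable at $\lambda$} if $F_\lambda(\sigma')\le F_\lambda(\sigma)+\tau$ for every switch $\sigma'$ of $\sigma$.
\end{defi}

\subsection{Key lemmas}
We first optimise over $y$. Put $D=\bigoplus_vg_vI_d$.

\begin{lemma}\label{kkt}
The supremum is attained, and $F_\lambda(\sigma)\le N\log4$. Let $y$ be a maximiser, let $R=M^{-1}$, and let $R_v$ be the diagonal block of $R$ at $v$. Then
\begin{enumerate}
\item[(i)] $x^*R_vx\le g_v$ for all $v\in V$ and $x\in\Phi$, with equality if $y_{v,x}>0$;
\item[(ii)] $\tr R_v\le dg_v$ and $\tr(Y_vR_v)=g_v\tr Y_v$ for all $v$;
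\item[(iii)] $M\succeq D^{-1}/N$.
\end{enumerate}
\end{lemma}
\begin{proof}
The domain is non-empty by \eqref{frame}. We have $M\preceq4I+Y$, and the penalty is at least $\frac14\tr Y=\frac14\sum y_{v,x}$ by \eqref{box}. So the objective is at most $\sum_j(\log(4+t_j)-t_j/4)$, where the $t_j\geq0$ are the eigenvalues of $Y$. This is at most $N\log4$ and tends to $-\infty$ as $y\to\infty$. The objective also tends to $-\infty$ when $y$ stays bounded and $M$ approaches a singular matrix. Hence the supremum is attained.

The derivative of the objective with respect to $y_{v,x}$ is $x^*R_vx-g_v$, which gives (i). Part (ii) follows from (i) and \eqref{frame}. By (ii), the positive matrix $D^{-1/2}RD^{-1/2}$ has trace at most $N$. Thus $R\preceq ND$, which is (iii).
\end{proof}

Next we use stability to compare the off-diagonal entries of $R$ with those of the tree. For $e\in E$ from $u$ to $v$ and $x\in\Phi$, put
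\[
w_{e,x}=a_e\,\big((\sigma_e^{-1}x)_v\big)^*R\,x_u.
\]

\begin{lemma}\label{switch}
If $\sigma$ is $\tau$-stable at $\lambda$ with $0\le\tau\le1$, then $\Re w_{e,x}\le\omega_e+\tau$ for all $e$ and $x$.
\end{lemma}
\begin{proof}
Write $\xi=x_u$, $\eta=(\sigma_e^{-1}x)_v$ and $w=w_{e,x}$. Keep $y$ fixed and apply the switch given by $e$ and $s_{x,\zeta}$. With $c=a_e(1-\zeta)$, this replaces $M$ by
\[
M'=M+c\,\xi\eta^*+\bar c\,\eta\xi^*
=M+\tfrac12(c\xi+\eta)(c\xi+\eta)^*-\tfrac12(c\xi-\eta)(c\xi-\eta)^*.
\]
This formula also holds when $e$ is a loop. By the matrix determinant lemma,
\begin{equation}\label{ratio}
\frac{\det M'}{\det M}=|1+(1-\zeta)w|^2-|1-\zeta|^2a_e^2\,(\xi^*R\xi)(\eta^*R\eta).
\end{equation}
The matrix $M'$ is a positive definite matrix minus a matrix of rank at most one, so it has at most one non-positive eigenvalue. If \eqref{ratio} is positive, then $M'\succ0$ and the same $y$ is admissible for the switched labelling. Stability therefore shows that \eqref{ratio} is at most $\exp(\tau)$ in every case.

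Average over all $\zeta$ with $\zeta^m=1$. The means of $1-\zeta$ and $|1-\zeta|^2$ are $1$ and $2$, so
\[
\Re w+|w|^2\le a_e^2(\xi^*R\xi)(\eta^*R\eta)+\tfrac12(\exp(\tau)-1).
\]
The vector $\sigma_e^{-1}x$ is a unimodular multiple of an element of $\Phi$. By Lemma \ref{kkt}(i) and Lemma \ref{aomoto}, the right-hand side is at most $a_e^2g_ug_v+\tau=\omega_e+\omega_e^2+\tau$. This is impossible if $\Re w>\omega_e+\tau$.
\end{proof}

\subsection{The maximum principle}
From now on we fix
\[
\tau=\frac1{2Nd\Delta}.
\]

\begin{prop}\label{maxp}
Let $\rho<\lambda\le3$. If $\sigma$ is $\tau$-stable at $\lambda$, then
\[
\lambda_{\max}(A_\sigma)\le\lambda-\frac1{2Ng_{\max}}.
\]
If moreover $\lambda-\rho<1/(8N^2B^2)$, then $\lambda_{\max}(A_\sigma)<\rho$.
\end{prop}
\begin{proof}
Let $y$ be a maximiser and fix $u\in V$. For $x\in\Phi$ we have
\[
Mx_u=(\lambda-b_u)x_u+(Y_ux)_u-\sum_{o(e)=u}a_e(\sigma_e^{-1}x)_{t(e)}.
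\]
Since $(Mx_u)^*Rx_u=1$, it follows that
\[
(\lambda-b_u)\,x^*R_ux+x^*Y_uR_ux=1+\sum_{o(e)=u}w_{e,x}.
\]
If $y_{u,x}>0$, then $x^*R_ux=g_u$. Lemmas \ref{aomoto} and \ref{switch} then give
\[
\Re(x^*Y_uR_ux)=\sum_{o(e)=u}(\Re w_{e,x}-\omega_e)\le\Delta\tau.
\]
Multiplying by $y_{u,x}$ and summing over $x$, we obtain
\[
\tr(Y_uR_uY_u)\le\Delta\tau\tr Y_u.
\]
By Lemma \ref{kkt}(ii) and the Cauchy--Schwarz inequality for $Y_uR_u^{1/2}$ and $R_u^{1/2}$,
\[
(g_u\tr Y_u)^2=\big(\tr(Y_uR_u)\big)^2\le\tr(Y_uR_uY_u)\,\tr R_u\le d\Delta\tau\,g_u\tr Y_u.
\]
Hence $g_u\tr Y_u\le d\Delta\tau=1/(2N)$ for every $u$, and so $Y\preceq D^{-1}/(2N)$. Together with Lemma \ref{kkt}(iii) this yields
\[
\lambda I-A_\sigma=M-Y\succeq\frac{D^{-1}}{2N},
\]
which proves the first claim. By Lemma \ref{growth},
\[
\frac1{2Ng_{\max}}\ge\frac{\sqrt{\lambda-\rho}}{2\sqrt2\,NB}.
\]
This exceeds $\lambda-\rho$ when $\lambda-\rho<1/(8N^2B^2)$, and the second claim follows.
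\end{proof}

\section{Proof of main results}\label{proofs}
\subsection{Existence}
Choose $\lambda$ with $0<\lambda-\rho<1/(8N^2B^2)$. Among the finitely many labellings, one maximises $F_\lambda$. It is $\tau$-stable, so Proposition \ref{maxp} gives $\lambda_{\max}(A_\sigma)<\rho$. This proves the existence statement in Theorem \ref{refl}.

\subsection{The algorithm}
Now let $W$ be $S_r$ or the group of $m$-th roots of unity, and let the weights be rational. Here and in the appendix, ``polynomial'' means polynomial in the size of $G$ and in $r$ or $m$. The numbers $N$, $|\Phi|$, $1/\tau$ and $\log B$ are polynomially bounded, and so is the number of switches of a labelling.

Let $K$ be the least integer with $2^{K}\ge32N^2B^2$. By Proposition \ref{compute} we can compute a rational number $\hat\rho$ with $\rho\le\hat\rho\le\rho+2^{-K}$. Put $\lambda_k=\hat\rho+2^{-k}$. For $0\le k\le K$ we have $\rho+2^{-k}\le\lambda_k\le3$. By the same proposition, there is a deterministic polynomial-time procedure that computes a rational number $\widetilde F_k(\sigma)$ within $\tau/4$ of $F_{\lambda_k}(\sigma)$.

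The algorithm starts from the trivial labelling and performs the following stage for $k=0,1,\dots,K$ in turn.
\begin{quote}
\emph{Stage $k$.} As long as some switch $\sigma'$ of the current labelling $\sigma$ satisfies $\widetilde F_k(\sigma')\ge\widetilde F_k(\sigma)+\tau/2$, replace $\sigma$ by the first such $\sigma'$.
\end{quote}
It outputs the labelling reached at the end of stage $K$.

\begin{proof}[Proof of Theorem \ref{main} and of the last part of Theorem \ref{refl}]
Each stage terminates, because $\widetilde F_k$ increases at every step. The labelling at the end of stage $k$ is $\tau$-stable at $\lambda_k$, so it satisfies $A_\sigma\preceq\lambda_kI$ by Proposition \ref{maxp}. Moreover
\[
\lambda_K-\rho\le2^{1-K}<\frac1{8N^2B^2},
\]
so the same proposition shows that the output satisfies $\lambda_{\max}(A_\sigma)<\rho$.

It remains to count the steps. At the start of stage $k$ we have
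\[
A_\sigma\preceq(\lambda_k+2^{-k})I.
\]
For $k\geq1$ this comes from the previous stage. For $k=0$ it holds because $\|A_\sigma\|\le1$ and $\hat\rho\ge-1$. By \eqref{frame} we may choose $y$ with $Y=2^{1-k}I$. Then $M\succeq2^{-k}I$. Since $g_v(\lambda_k)\le2^k$, the penalty is at most $2N$. So stage $k$ starts with
\[
F_{\lambda_k}(\sigma)\ge-N(k\log2+2),
\]
while $F_{\lambda_k}\le N\log4$ throughout by Lemma \ref{kkt}. The stage therefore has at most $2N(k+4)/\tau+1$ steps. Each step takes polynomial time, and $K$ is polynomially bounded.
\end{proof}

\begin{proof}[Proof of Corollary \ref{bip}]
Changing the sign of a function on one side of the bipartition conjugates $A_\sigma$ to $-A_\sigma$. So the first statement follows from Theorem \ref{main}. For the second, take $G=K_{k,l}$. Its non-zero eigenvalues are $\pm\sqrt{kl}$, and $\rho(G)=\sqrt{k-1}+\sqrt{l-1}$. Every covering of it is simple and $(k,l)$-biregular.
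\end{proof}

\appendix
\section{On the computation of $\rho$ and $F_\lambda$}\label{app}
We use the ellipsoid method in the following form, a special case of \cite[Theorem 4.3.13]{GLS}. Let $\phi:\R^j\to\R$ be convex with Lipschitz constant $L\ge2$, given by an oracle that evaluates it at rational points to any requested accuracy. Let $Q$ be a box with rational vertices and non-empty interior. Then $\min_Q\phi$ can be computed to within $\varepsilon$ by a deterministic oracle algorithm, in time polynomial in $j$, the encoding length of $Q$, $\log L$ and $\log(1/\varepsilon)$.

\begin{prop}\label{compute}
Let $0<\varepsilon,\delta\le1$ be rational. The number $\rho$ can be computed to within $\varepsilon$. Given a rational $\lambda\in[\rho+\delta,3]$ and a labelling $\sigma$, so can $g_v(\lambda)$ and $F_\lambda(\sigma)$. The time needed is polynomial in the size of $G$, in $r$ or $m$, and in the encoding lengths of $\lambda$, $\delta$ and $\varepsilon$.
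\end{prop}
\begin{proof}
\emph{The number $\rho$.} We use a min-max formula of the kind found in \cite{Le} and \cite{GK}. For $Z\in(0,\infty)^E$ let $\Lambda(Z)$ be the largest of the numbers
\[
b_{t(e)}+\frac1{Z_e}+\sum_{\substack{o(f)=t(e)\\ f\ne\bar e}}a_f^2Z_f\quad(e\in E),\qquad b_v+\sum_{o(f)=v}a_f^2Z_f\quad(v\in V).
\]
Suppose that $\Lambda(Z)\le\mu$, and truncate the branch at $e$ at a finite depth. Induction on the depth, using Schur complements, shows that $\mu-A_T$ is positive definite on the truncated branch and that the root entry of its inverse is at most $Z_e$. One more Schur complement shows that $\mu-A_T\succeq0$ on every ball. Hence $\mu\ge\rho$. If $\mu>\rho$, letting the depth tend to infinity gives
\begin{equation}\label{least}
z_e(\mu)\le Z_e\qquad(e\in E).
\end{equation}
Conversely, let $\rho<\mu\le3$. By \eqref{rec} and \eqref{box}, the point $z(\mu)$ lies in $Q=[1/4,4/\alpha^2]^E$ and satisfies $\Lambda(z(\mu))=\mu$. So $\rho=\min_Q\Lambda$. Replacing $1/Z_e$ by its tangent line for $Z_e<1/4$ extends $\Lambda|_Q$ to a convex Lipschitz function on $\R^E$, and the ellipsoid method applies.

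\emph{The Green function.} We claim that
\[
z_e(\lambda)=\min_{Z\in Q}\Big(Z_e+\delta^{-2}\max\big(\Lambda(Z)-\lambda,0\big)\Big).
\]
The value $z_e(\lambda)$ is attained at $Z=z(\lambda)$. For any $Z\in Q$ put $t=\max(\Lambda(Z)-\lambda,0)$. By the spectral theorem $|z_e'|\le\delta^{-2}$ on $[\lambda,\infty)$. So \eqref{least} gives $Z_e\ge z_e(\lambda+t)\ge z_e(\lambda)-t\delta^{-2}$, proving the claim. Thus every $z_e(\lambda)$ can be computed. We then obtain $g_v(\lambda)$ from \eqref{rec}, since $1/g_v\ge\delta$.

\emph{The function $F_\lambda$.} Let $y$ be a maximiser. Lemma \ref{kkt} gives $M\succeq(\delta/N)I$ and
\[
\sum_{v,x}g_vy_{v,x}=\tr(YR)=N-\tr\big((\lambda I-A_\sigma)R\big)\le N+4N/\delta.
\]
So $y$ lies in the box $[0,20N/\delta]^{V\times\Phi}$. Let $\psi(t)=\log t$ for $t\ge\delta/(2N)$, and continue $\psi$ to smaller $t$ along its tangent line. The function
\[
\tr\psi(M)-\sum_{v,x}g_vy_{v,x}
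\]
is concave on all of $\R^{V\times\Phi}$, and the logarithm of its Lipschitz constant is polynomially bounded. It agrees with the original objective near the maximiser. By concavity, its maximum over the box is therefore $F_\lambda(\sigma)$. It can be evaluated to any accuracy in polynomial time by approximating the $g_v$ and the eigenvalues of the Hermitian matrix $M$. A last application of the ellipsoid method completes the proof.
\end{proof}

\end{document}
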